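\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dtv}{d_{\rm TV}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Krylov--Safonov estimates in Hilbert spaces and global solvability of forward-backward SPDEs with boundary noise and boundary control}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Krylov--Safonov estimate whose constants do not depend on the dimension. It holds for elliptic diffusion matrices at bounded Hilbert--Schmidt distance from the identity, and fails in every larger Schatten class. We deduce that nondegenerate fully coupled forward-backward systems in Hilbert spaces have a unique strong solution on any time interval, without monotonicity or smallness assumptions.
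\end{abstract}

\section{Introduction}
This paper deals with the solvability, on a given probability space and on a time interval of arbitrary length, of coupled systems such as
\begin{equation}\label{concrete}
\left\{\begin{array}{l}
\partial_t y=\partial_\xi^2y+\bar F(\xi,y,p)+g(\xi)\dot W(t,\xi)+\sum_{j=1}^m\bar\sigma_j(\xi,y,p)\dot W^j_t,\qquad \xi\in(0,\pi),\\[3pt]
\partial_\xi y(t,0)=b^1(y_t,p_t)+\dot{\tilde W}_t,\qquad \partial_\xi y(t,\pi)=b^2(y_t,p_t),\\[3pt]
-dp=[\partial^2_\xi p+\bar f(\xi,y,p)]\,dt-Z_t\,d\hat W_t,\qquad \partial_\xi p(t,0)=\partial_\xi p(t,\pi)=0,\\[3pt]
y(0,\xi)=x(\xi),\qquad p(T,\xi)=\bar\phi(\xi,y(T,\xi)).
\end{array}\right.
\end{equation}
Here $\dot W$ is a space-time white noise, $W^j$ and $\tilde W$ are real Wiener processes, and $\hat W$ collects these independent noises. The backward unknown $p$ acts on the heat equation through the drift, the boundary controls $b^1,b^2$ and the intensity of the noise. We study \eqref{concrete} as an instance of the evolution system
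\begin{equation}\label{fb}
\left\{\begin{array}{l}
dX_t=[AX_t+Bb(t,X_t,Y_t)+F(t,X_t,Y_t,Z_t)]\,dt\\
\hspace{3.5cm}+[G+\sigma(t,X_t,Y_t)]\,dW_t+\tilde G\,d\tilde W_t,\\[3pt]
-dY_t=[A_1Y_t+f(t,X_t,Y_t,Z_t)]\,dt-Z_t\,d\hat W_t,\\[3pt]
X_0=x,\qquad Y_T=\phi(X_T),
\end{array}\right.
\end{equation}
in which both $X$ and $Y$ are Hilbert space valued and $A,A_1,B,\tilde G$ are unbounded.

Lipschitz coefficients do not suffice for global solvability, even in dimension one \cite{Anto}. One remedy is monotonicity, exploited by the bridge method of Hu and Peng \cite{HP95}. Guatteri and Masiero \cite{GM} carried that method over to the Hamiltonian system of a convex control problem with boundary noise and boundary control, and so obtained optimal controls in the strong formulation.

The other remedy is nondegeneracy of the noise. It underlies the four step scheme of \cite{MPY} and the theorem of Delarue \cite{D02}, which gives global well-posedness in finite dimensions with no sign condition. In Hilbert spaces this route has led to local existence \cite{Gua}. The obstruction to a global result, pointed out in the introduction of \cite{GM}, is the lack of a priori estimates for the associated quasilinear equation. Indeed, if $Y_t=\theta(t,X_t)$, the diffusion coefficient of $X$ is only as regular as the unknown function $\theta$. One therefore needs a continuity estimate that uses no regularity of the coefficients. In $\R^n$ this is the theorem of Krylov and Safonov \cite{KS}, see \cite{D03}, but its constants degenerate as $n\to\infty$.

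The dimension-free estimates known to us use a modulus of continuity of the diffusion coefficient \cite{PZ,PW}, or smallness of its oscillation in the spirit of Cordes \cite{Cor}. H\"older continuity is likewise assumed in the uniqueness theory for multiplicative noise \cite{ABGP,Han} and for drifts of the critical form $(-A)^{1/2}b$ \cite{Pri,ABOS}.

We prove that a Krylov--Safonov theorem does hold in infinite dimensions. If the diffusion matrix satisfies
\[
a(t,x)\ge\nu I,\qquad \|a(t,x)-I\|_{\rm HS}\le\kappa,
\]
with $\kappa$ arbitrarily large, then the transition probabilities are H\"older continuous in total variation, with exponent and constant independent of the dimension (Theorem \ref{KS}). Critical drifts of any size and arbitrary independent additive Wiener noise are allowed. Both the Hilbert--Schmidt norm and the order of the drift are optimal (Proposition \ref{sharp}). From this estimate we obtain Delarue's theorem for \eqref{fb} (Theorem \ref{main}). We also obtain $C^{1,\alpha}$ regularity of the value function when the control acts on the boundary and on the noise and the costs are merely Lipschitz (Theorem \ref{value}); compare \cite{dFSW}, where $C^{1,1}$ regularity is derived from semiconcavity and semiconvexity.

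The proof starts from the parabolic Alexandrov--Bakelman--Pucci method \cite{K76,Tso}, in the form that slides paraboloids \cite{Cab,Sav}. We measure contact sets with the law of the Ornstein--Uhlenbeck process. The Jacobian then contains a Carleman--Fredholm determinant, as in the change of variables on Wiener space \cite{Ram,FU}, and $\nu,\kappa$ control it. The covering lemma of the classical proof is not available. We replace it by a pigeonhole argument on the opening of the paraboloids: for a suitable opening, outside a set of small measure, the Jacobian is either negligible or at most slightly larger than one. The idea of dispensing with localization by increasing the opening is due to Mooney \cite{Moo}, in the elliptic case and with constants depending on $n$. The passage from a H\"older to a Lipschitz bound for $\theta$ follows the plan of \cite{D03}, with a Cameron--Martin shift in place of differentiation.

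Section 2 contains the notation, the assumptions and the example. The results are stated in Section 3. Section 4 proves the Krylov--Safonov estimate and Section 5 solves the forward-backward system.

\section{Preliminaries and statement of the problem}
\subsection{Notation}
The spaces $H,K,U,\Xi,\tilde\Xi$ are real separable Hilbert spaces, possibly finite dimensional. We write $L_2$ for Hilbert--Schmidt operators and $\|\cdot\|_2$ for their norm. The processes $W,\tilde W$ are independent cylindrical Wiener processes on $\Xi,\tilde\Xi$, and $(\F_t)$ is the augmented filtration of $\hat W=(W,\tilde W)$. For a random variable $\zeta$ we put $\|\zeta\|=(\E|\zeta|^2)^{1/2}$. The $\alpha$-H\"older seminorm is $[\,\cdot\,]_\alpha$, so that $[\,\cdot\,]_1$ is the Lipschitz constant. Finally,
\[
\dtv(\zeta,\zeta')=\sup_{0\le\varphi\le1}|\E\varphi(\zeta)-\E\varphi(\zeta')|.
\]
The supremum is the same over Borel or over Lipschitz functions. Hence $\dtv$ is lower semicontinuous under convergence in law.

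\subsection{The forward-backward system}
Fix $T>0$. The assumptions on the linear part of the forward equation are denoted by {\bf(A)}.
\begin{itemize}
\item[\bf(A.1)] $A$ is self-adjoint on $H$, and $Ae_k=-\lambda_ke_k$ for an orthonormal basis $(e_k)$, where $\lambda_k\ge0$ and $\sum_k(1+\lambda_k)^{-1}<\infty$.
\item[\bf(A.2)] $B=(I-A)^{1/2}B_0$ with $B_0\in L(U,H)$.
\item[\bf(A.3)] $G\in L(\Xi,H)$ and $GG^*\ge I$. Moreover $\tilde G=(I-A)D_1$ with $D_1\in L(\tilde\Xi,H)$, and $\int_0^T\|e^{tA}\tilde G\|_2^2\,dt<\infty$.
\end{itemize}
In particular $|e^{tA}B|\le2|B_0|t^{-1/2}$ for $t\le1$. The case $GG^*\ge cI$, $c>0$, reduces to (A.3) on multiplying the norm of $H$ by a constant. For $\sigma\in L_2(\Xi,H)$ we set
\[
a(\sigma)=I+G\sigma^*+\sigma G^*+\sigma\sigma^*,\qquad\text{so that}\qquad (G+\sigma)(G+\sigma)^*=a(\sigma)+(GG^*-I).
\]
The remaining assumptions are denoted by {\bf(B)}.
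\begin{itemize}
\item[\bf(B.1)] $A_1$ generates a $C_0$-semigroup of contractions on $K$.
\item[\bf(B.2)] The maps $b,F,\sigma,f,\phi$ are Borel, with values in $U,H,L_2(\Xi,H),K,K$ respectively. They are Lipschitz in those of the variables $(x,y,z)\in H\times K\times L_2(\Xi\times\tilde\Xi,K)$ on which they depend, uniformly in $t$. They are bounded on $\{y=0,\ z=0\}$; in particular $\phi$ is bounded.
\item[\bf(B.3)] $a(\sigma(t,x,y))\ge\nu I$ for some $\nu\in(0,1]$ and all $t,x,y$.
\end{itemize}
When $G=I$, condition (B.3) is the usual uniform ellipticity. When $G\sigma^*=0$ it holds automatically.

A \emph{mild solution} of \eqref{fb} is a predictable triple $(X,Y,Z)$ that satisfies both equations in the variation of constants form, with $X,Y$ mean square continuous and $\E\int\|Z_s\|_2^2\,ds<\infty$. On any given time interval we use the norm
\begin{equation}\label{norm}
\sup_s\|X_s\|+\sup_s\|Y_s\|+\Big(\E\int\|Z_s\|_2^2\,ds\Big)^{1/2}.
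\end{equation}

\subsection{Heat equation with Neumann boundary conditions}
For \eqref{concrete} take $H=K=L^2(0,\pi)$, and let $A=A_1$ be the Neumann Laplacian. Put $B(u^1,u^2)=-u^1\delta_0+u^2\delta_\pi$ and $\tilde G=-\delta_0$. On $\Xi=L^2(0,\pi)\times\R^m$ define
\[
G(h,r)=gh,\qquad \sigma(x,y)(h,r)=\sum_jr_j\bar\sigma_j(\cdot,x(\cdot),y(\cdot)).
\]
The eigenvalues of $-A$ are $k^2$ and the eigenfunctions are uniformly bounded. Hence (A) holds, after rescaling the norm, if $g$ and $1/g$ are bounded. Since $G\sigma^*=0$, (B) holds under the following conditions: the Borel functions $\bar F,\bar\sigma_j,\bar f,\bar\phi$ are bounded and Lipschitz in $(y,p)$ uniformly in $\xi$, and $b^1,b^2$ are bounded and Lipschitz on $H\times K$.

One may also take $K=H^1(0,\pi)$, provided that $f$ and $\phi$ satisfy (B.2) for this space. The boundary controls can then depend on the traces $p(t,0)$ and $p(t,\pi)$, as they do in a Hamiltonian system.

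\section{Main results}
\subsection{The Krylov--Safonov estimate}
Consider the forward equation
\begin{equation}\label{fw}
dX_t=[AX_t+Bb(t,X_t)]\,dt+[G+\sigma(t,X_t)]\,dW_t+\tilde G\,d\tilde W_t,
\end{equation}
where $b,\sigma$ are Borel and
\begin{equation}\label{ell}
|b(t,x)|+\|\sigma(t,x)\|_2\le\Delta,\qquad a(\sigma(t,x))\ge\nu I.
\end{equation}
We assume that $b,\sigma$ are Lipschitz in $x$, uniformly in $t$, so that there is a unique mild solution $X^{s,x}$ starting from $x$ at time $s$. Let $O^{s,x}$ be the solution for $b=0$, $\sigma=0$.

\begin{theorem}\label{KS}
Assume {\bf(A)} and \eqref{ell}. There are $\alpha\in(0,1)$ and $C$, depending only on $\Delta,\nu,|G|,|B_0|$, with the following properties.
\begin{itemize}
\item[(i)] For $0<t-s\le1$ and $x,x'\in H$,
\begin{equation}\label{tv}
\dtv\big(X^{s,x}_t,X^{s,x'}_t\big)\le C\Big(\frac{|x-x'|}{\sqrt{t-s}}\Big)^\alpha.
\end{equation}
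\item[(ii)] For $0<\tau<\delta\le1\wedge T$, $x\in H$ and every Borel function $\varrho\ge0$,
\[
\E\int_\tau^\delta\varrho(t,X^{0,x}_t)\,\frac{dt}t\le C+C\,\E\int_\tau^\delta e^{\varrho(t,O^{0,x}_t)}\,\frac{dt}t .
\]
\end{itemize}
In particular the constants are independent of $\dim H$, of $A$ and $\tilde G$, and of the Lipschitz constants of $b$ and $\sigma$.
\end{theorem}

Part (ii) is an infinite dimensional form of Krylov's estimate on occupation measures. The proof of the theorem is in Section \ref{secKS}.

\begin{proposition}\label{sharp}
Let $\dim H=\infty$, $G=I$ and $\tilde G=0$. Then \eqref{tv} fails, for every choice of $C$ and $\alpha$, in each of the following classes of equations:
\begin{itemize}
\item[(a)] $b=0$, $a(\sigma)\ge I/2$, and $\sigma$ has Schatten norm of order $q$ at most $1$, where $q>2$ is given;
\item[(b)] $\sigma=0$, $|b|\le1$, $U=H$ and $B=(I-A)^\rho$, where $\rho\in(1/2,1)$ is given.
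\end{itemize}
\end{proposition}
\begin{proof}
(a) Take coefficients that involve only the first $n$ coordinates, and rescale parabolically towards small times. In the limit $A$ disappears. Thus \eqref{tv} would give $\dtv(X^{0,0}_R,X^{0,e_1}_R)\le CR^{-\alpha/2}$ for every $R>0$, for equations of the same class in $\R^n$ with $A=0$.

Let $\epsilon=n^{-1/q}$. Let $\chi:\R\to[-1,1]$ be Lipschitz, equal to $-1$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$. For large $n$ the equation
\[
dX_t=\big(1+\epsilon\chi(|X_t|^2-nt)\big)^{1/2}\,dW_t
\]
belongs to the class. Put $\xi^-=\sqrt{1-\epsilon}\,W$ and $\xi^+=e_1+\sqrt{1+\epsilon}\,W$. Then
\[
|\xi^\pm_t|^2-nt=|\xi^\pm_0|^2\pm\epsilon nt+m^\pm_t,
\]
where $m^\pm$ are martingales with $\frac d{dt}\E|m_t^\pm|^2\le c(1+nt)$ for a numerical constant $c$. The submartingale $\int_0^t(1+\epsilon nr)^{-2}\,d|m^\pm_r|^2$ dominates $(1+\epsilon nt)^{-2}|m^\pm_t|^2$. By Doob's inequality,
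\[
\mathbb P\Big(\sup_{t\le R}\frac{|m^\pm_t|}{1+\epsilon nt}\ge\frac13\Big)\le\frac{9c\log(1+\epsilon nR)}{\epsilon^2n}\longrightarrow0\qquad(n\to\infty).
\]
Outside these events the two solutions coincide with $\xi^-$ and $\xi^+$, and they lie on opposite sides of the sphere $|x|^2=nR+1/2$ at time $R$. So their distance $\dtv$ tends to $1$, a contradiction for large $R$.

(b) Let $b(x)=\chi_1(\sqrt{\lambda_k}\langle x,e_k\rangle)e_k$, where $\chi_1(r)=(-1)\vee(r\wedge1)$. The process $\xi_t=\sqrt{\lambda_k}\langle X_{t/\lambda_k},e_k\rangle$ has unit diffusion and drift $-\xi+c_k\chi_1(\xi)$, with $c_k=(1+\lambda_k)^\rho\lambda_k^{-1/2}\to\infty$. Started at $\pm1$, it keeps its sign on $[0,R]$ with probability tending to $1$. This again contradicts the bound $CR^{-\alpha/2}$.
\end{proof}

\subsection{Regularity of the value function}
Let $\mathcal U$ be a compact metric space. Let $b:\mathcal U\to U$ and $\sigma:\mathcal U\to L_2(\Xi,H)$ be continuous, with $a(\sigma(u))\ge\nu I$. Let $l:H\times\mathcal U\to\R$ and $h:H\to\R$ be bounded, uniformly continuous and $1$-Lipschitz in $x$. For predictable $\mathcal U$-valued controls consider
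\begin{gather*}
dX_s=[AX_s+Bb(u_s)]\,ds+[G+\sigma(u_s)]\,dW_s+\tilde G\,d\tilde W_s,\qquad X_t=x,\\
V(t,x)=\inf_u\E\Big[\int_t^Tl(X_s,u_s)\,ds+h(X_T)\Big].
\end{gather*}

\begin{theorem}\label{value}
Assume {\bf(A)}. For $t<T$ the function $V(t,\cdot)$ is Fr\'echet differentiable and its gradient takes values in $D((I-A)^{1/2})$. For some $\alpha\in(0,1)$ and $C$,
\[
\big|(I-A)^{1/2}\big(DV(t,x)-DV(t,x')\big)\big|\le C(T-t)^{-(1+\alpha)/2}|x-x'|^\alpha .
\]
\end{theorem}
\begin{proof}
Put $|k|_-=|(I-A)^{-1/2}k|$ and $k_s=e^{(s-t)A}k$, so that $|k_s|\le C(s-t)^{-1/2}|k|_-$. Using the same control from both points shows that $|V(t,x+k)-V(t,x)|\le C(T-t)^{-1/2}|k|_-$. It is therefore enough to prove that difference quotients are uniformly H\"older:
\begin{equation}\label{four}
|V(t,x+k)-V(t,x)-V(t,x'+k)+V(t,x')|\le C(T-t)^{-(1+\alpha)/2}|x-x'|^\alpha|k|_- .
\end{equation}
Replace $\mathcal U$ by a finite net, project on the first $n$ coordinates, and mollify $l,h$. Each operation changes the cost by an arbitrarily small amount, uniformly in the control. So we may suppose that $H=\R^n$, $\mathcal U=\{1,\dots,m\}$ and $l(\cdot,i),h\in C_b^\infty$.

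Let $\Sigma_0=GG^*-I+\tilde G\tilde G^*$, $a_i=a(\sigma(i))$ and $\mathcal L_i=\frac12\tr((\Sigma_0+a_i)D^2)+\langle Bb(i),D\rangle$. Consider
\[
\partial_sV^\epsilon+\langle Ax,DV^\epsilon\rangle-\epsilon\log\sum_i\exp\big(-\epsilon^{-1}(\mathcal L_iV^\epsilon+l(x,i))\big)=0,\qquad V^\epsilon(T,\cdot)=h.
\]
After the substitution $x=e^{sA}y$ this is a smooth, concave, uniformly parabolic equation. By the finite dimensional Evans--Krylov and Schauder theory \cite[Chapter 6]{K87}, it has a bounded classical solution with bounded space derivatives of every order. By comparison, $|V^\epsilon-V|\le\epsilon T\log m$.

By the mean value theorem, $w(s,y)=V^\epsilon(s,y+k_s)-V^\epsilon(s,y)$ satisfies
\[
\Big|\partial_sw+\langle Ay,Dw\rangle+\sum_i\pi_i(s,y)\mathcal L_iw\Big|\le|k_s|,\qquad|w(T,\cdot)|\le|k_T|,
\]
where the $\pi_i$ are probability weights, Lipschitz in $y$. The operator on the left belongs to an equation \eqref{fw}, with $I$, $(\sum\pi_ia_i)^{1/2}-I$ and $\Sigma_0^{1/2}$ in the roles of $G$, $\sigma$ and $\tilde G$. The Feynman--Kac formula and \eqref{tv} give
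\[
|w(t,x)-w(t,x')|\le C|x-x'|^\alpha\Big((T-t)^{-\alpha/2}|k_T|+\int_t^T(s-t)^{-\alpha/2}|k_s|\,ds\Big).
\]
For $s-t>1$ we used that $\dtv$ is nonincreasing in time. The constants do not depend on $n,m,\epsilon$ or the mollification, and \eqref{four} follows.
\end{proof}

\subsection{Global solvability of the forward-backward system}
\begin{theorem}\label{main}
Assume {\bf(A)} and {\bf(B)}. For every $T>0$ and every $x\in H$, system \eqref{fb} has a unique mild solution. It depends on $x$ in a Lipschitz way in the norm \eqref{norm}. Moreover $Y_t=\theta(t,X_t)$ for a bounded Borel function $\theta:[0,T]\times H\to K$ with $\sup_t[\theta(t,\cdot)]_1<\infty$.
\end{theorem}

The proof is in Section \ref{secFB}.

\begin{remark}
For finite dimensional spaces, with $A=0$, $A_1=0$, $B=0$, $\tilde G=0$ and $G=I$, we recover the existence and uniqueness theorem of \cite{D02}. A term $\bar\sigma(y,p)\dot W(t,\xi)$ multiplying the white noise is not Hilbert--Schmidt and is not covered. Proposition \ref{sharp} shows that the a priori estimate fails beyond our assumptions. It does not decide whether Theorem \ref{main} fails there too.
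\end{remark}

\section{Proof of Theorem \ref{KS}}\label{secKS}
In the first two subsections $H=\R^n$ and $A\le0$ is a diagonal matrix. We consider
\[
\mathcal Lw=\partial_tw+\tfrac12\tr(aD^2w)+\langle Ax+\beta,Dw\rangle,
\]
where the symmetric matrix $a(t,x)$ and the vector $\beta(t,x)$ are smooth, with bounded derivatives, and
\begin{equation}\label{fin}
a\ge\nu I,\qquad\|a-I\|_2\le\kappa,\qquad|(I-A)^{-1/2}\beta|\le\kappa .
\end{equation}
In these two subsections all constants depend only on $\nu\in(0,1]$ and $\kappa$.

\subsection{A Gaussian Alexandrov--Bakelman--Pucci inequality}
Let $\Theta(r)=r-\log(1+r)\ge0$ for $r>-1$. For a symmetric matrix $M>-I$ we have $\det(I+M)=\exp(\tr M-\tr\Theta(M))$.

\begin{lemma}\label{matrix}
If $a$ satisfies \eqref{fin} and $M>-I$ is symmetric, then
\[
-\tr((a-I)M)-\tr\Theta(M)\le\min\Big\{\kappa\|M\|_2,\ \frac{4\kappa^2}\nu+1-\frac\nu4\|M\|_2\Big\}.
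\]
\end{lemma}
\begin{proof}
The first bound follows from the Cauchy--Schwarz inequality. For the second, use an orthonormal basis in which $M=\operatorname{diag}(m_i)$. Put $c=1-\nu/2$ and $d_i=(a_{ii}-1)/c$. Then $1+d_i\ge\nu/2$, so $\Theta(d_i)\le d_i^2/(1+d_i)\le2d_i^2/\nu$. The inequality $\log r\le r-1$ at $r=(1+d_i)(1+m_i)$ reads $-d_im_i\le\Theta(d_i)+\Theta(m_i)$. Multiplying by $c$ and summing,
\[
-\tr((a-I)M)-\tr\Theta(M)\le\frac{4\kappa^2}\nu-\frac\nu2\tr\Theta(M).
\]
Finally $\Theta(m_i)\ge m_i^2/(2+2|m_i|)\ge m_i^2/(2+2\|M\|_2)$, whence $\tr\Theta(M)\ge\frac12(\|M\|_2-1)$.
\end{proof}

Fix $0<\tau<\delta\le1$ and put $s_0=\log\tau$, $s_1=\log\delta$, $L=s_1-s_0$. Let $Q_t=\int_0^te^{2rA}\,dr$, and let $\gamma$ be the standard Gaussian measure on $\R^n$. We use the variables
\[
t=e^s,\qquad x=Q_t^{1/2}y,\qquad (s,y)\in[s_0,s_1]\times\R^n,
\]
in which the law of the Ornstein--Uhlenbeck process started at $0$ is $\gamma$ at all times. Put $S=S(s)=tQ_t^{-1}$. Given a smooth function $w(t,x)$, define
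\[
v(s,y)=w(t,x),\qquad p=SD_yv,\qquad M=S^{1/2}D_y^2v\,S^{1/2}=tD_x^2w .
\]
Since $\dot Q_t=I+2AQ_t$, the chain rule gives $\partial_sv=t(\partial_tw+\langle Ax,D_xw\rangle)+\frac12\langle y,p\rangle$. Therefore
\begin{equation}\label{L}
2t\,\mathcal Lw=2\partial_sv-\langle y,p\rangle+\tr(aM)+2\langle Q_t^{1/2}\beta,p\rangle .
\end{equation}
We shall use two elementary facts. First, $(I-A)Q_t\le\frac32I$ for $t\le1$, so $|Q_t^{1/2}\beta|\le2\kappa$. Second, $S^{-1}=Q_t/t$ is nonincreasing in $t$, because $e^{2tA}$ is.

\begin{lemma}\label{ABP}
There is a constant $C_1$ with the following property. Let $w$ be bounded and smooth on $[0,\delta]\times\R^n$, with $w(\delta,\cdot)\ge0$. Suppose that $2t\,\mathcal Lw\le\varrho$, where $\varrho$ is Borel and vanishes for $t\le\tau$. Then for $|x_0|^2\le\tau$,
\begin{equation}\label{abp}
L-2w(0,x_0)-C_1\le\int_{\{2v\le L\}}e^{\varrho}\,\Psi\big(|p|+\|M\|_2\big)\,ds\,\gamma(dy),
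\end{equation}
where $\Psi(r)=\exp\big(\min\{4\kappa r,\ C_1-\nu r/4\}\big)$.
\end{lemma}
\begin{proof}
\emph{Step 1: the contact set.} Define
\[
\psi(s,y,z)=s+2v(s,y)+\langle S(s)^{-1}(z-y),z-y\rangle,\qquad \psi_*(s,z)=\min_y\psi(s,y,z).
\]
Since $v$ is bounded, the minimum is attained and $\psi_*$ is continuous. Also $\psi_*(s_1,z)\ge s_1$. The equation $D_y\psi=0$ is equivalent to $z=y+p(s,y)$. Let
\begin{gather*}
\Phi(s,y)=\big(\psi(s,y,y+p),\ y+p\big),\\
\Gamma=\{(s,y):\ 2v\le L,\ I+M\ge0,\ \psi_s\ge0\},
\end{gather*}
where $\psi_s$ is the partial derivative of $\psi$ in its first variable, evaluated at $(s,y,y+p)$. We claim that
\begin{equation}\label{onto}
\Phi(\Gamma)\supset\{(\eta,z):\ \psi_*(s_0,z)<\eta<s_1\}.
\end{equation}
Given such a pair, let $s$ be the last time at which $\psi_*(s,z)\le\eta$. Then $s<s_1$ and $\psi_*(s,z)=\eta$. Let $y$ be a minimizer at this time. The first and second order conditions give $z=y+p$ and $I+M\ge0$. For $s'>s$ we have $\psi(s',y,z)>\eta=\psi(s,y,z)$, so $\psi_s\ge0$. Finally $2v\le\eta-s\le L$. This proves \eqref{onto}.

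\emph{Step 2: the measure of the image.} Let $X$ solve $dX=(AX+\beta)\,dt+a^{1/2}dW$ with $X_0=x_0$, where $W$ is a Wiener process in $\R^n$. Let $O_t=\int_0^te^{(t-r)A}dW_r$. We have $\|a^{1/2}-I\|_2\le\kappa$ and $|e^{rA}\beta|\le2\kappa r^{-1/2}$, and therefore
\[
\|X_\tau-O_\tau\|\le(1+5\kappa)\sqrt\tau .
\]
By It\^o's formula, $\E w(\tau,X_\tau)\le w(0,x_0)$. Take $z=Q_\tau^{-1/2}O_\tau$, which has law $\gamma$, and use $y=Q_\tau^{-1/2}X_\tau$ as a competitor in the minimum. This gives
\[
\int\psi_*(s_0,z)\,\gamma(dz)\le s_0+2w(0,x_0)+(1+5\kappa)^2.
\]
So the right side of \eqref{onto} has $d\eta\otimes\gamma$ measure at least $L-2w(0,x_0)-(1+5\kappa)^2$.

\emph{Step 3: the Jacobian.} Along $z=y+p$ we have $D_y\psi=0$. Hence the first row of $D\Phi$ equals $(\psi_s,0)$ plus a linear combination of the other rows, and
\[
\det D\Phi=\psi_s\det(I+SD_y^2v)=\psi_s\det(I+M).
\]
By the area formula, the $d\eta\otimes\gamma$ measure of $\Phi(\Gamma)$ is at most $\int_\Gamma\mathcal J\,ds\,\gamma(dy)$, where
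\[
\mathcal J=\psi_s\det(I+M)\exp\big(-\langle y,p\rangle-\tfrac12|p|^2\big).
\]
Since $S^{-1}$ is nonincreasing, $\psi_s\le1+2\partial_sv\le e^{2\partial_sv}$. At points of $\Gamma$ where $\mathcal J>0$, identity \eqref{L} now yields
\begin{align*}
\log\mathcal J&\le2\partial_sv+\tr M-\langle y,p\rangle-\tr\Theta(M)-\tfrac12|p|^2\\
&\le\varrho-\tr((a-I)M)-\tr\Theta(M)+4\kappa|p|-\tfrac12|p|^2 .
\end{align*}
By Lemma \ref{matrix}, $\mathcal J\le e^\varrho\Psi(|p|+\|M\|_2)$ on $\Gamma$ if $C_1$ is large enough. Together with Step 2 this proves \eqref{abp}.
\end{proof}

\subsection{The growth lemma}
In this subsection we fix $L=12(2+C_1)$, so that $\tau=e^{-L}\delta$. Let $\mu$ be the probability measure $L^{-1}ds\otimes\gamma$ on $[s_0,s_1]\times\R^n$.

\begin{lemma}\label{growth}
There is a constant $C_2\ge1$ with the following property. If $w\ge0$ is bounded and smooth on $[0,\delta]\times\R^n$, $\mathcal Lw\le0$, and $w(0,x_0)\le1$ for some $x_0$ with $|x_0|^2\le\tau$, then $\mu(v\le C_2)\ge2/3$.
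\end{lemma}
\begin{proof}
For $k\ge1$ apply \eqref{abp} to $w/k$, with $\varrho=0$. We obtain
\[
\frac{11}{12}\le\int I_k\,d\mu,\qquad I_k=\mathbf 1_{\{2v\le kL\}}\Psi\Big(\frac{|p|+\|M\|_2}k\Big).
\]
Let $N=v+|p|+\|M\|_2$. By the form of $\Psi$ there are constants $0<\epsilon<1<R$ such that
\[
I_k\le\tfrac{13}{12}\ \text{ if }N\le\epsilon k,\qquad I_k\le\tfrac1{12}\ \text{ if }N>Rk,\qquad I_k\le e^{C_1}\ \text{ everywhere}.
\]
Choose an integer $J\ge12e^{C_1}$ and put $k_j=(R/\epsilon)^j$. The sets $\{\epsilon k_j<N\le Rk_j\}$, $1\le j\le J$, are disjoint, so one of them has measure at most $1/J$. For that $j$,
\[
\frac{11}{12}\le\Big(\mu(N\le\epsilon k_j)+\frac1{12}\Big)+\frac{e^{C_1}}J+\frac1{12}.
\]
Thus $\mu(N\le\epsilon k_j)\ge2/3$. Since $v\le N$, we can take $C_2=k_J$.
\end{proof}

Now let $w$ be smooth, with $\mathcal Lw=0$ and $0\le w\le1$. With $c_0=1/(3C_2)$ we claim that
\begin{equation}\label{osc}
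|w(0,0)-w(0,x_0)|\le1-c_0\qquad\text{whenever }|x_0|^2\le e^{-L}\delta .
\end{equation}
Otherwise $w<c_0$ at one of the two points and $1-w<c_0$ at the other. Apply Lemma \ref{growth} to $w/c_0$ and to $(1-w)/c_0$. Then the disjoint sets $\{v\le1/3\}$ and $\{v\ge2/3\}$ both have measure at least $2/3$, which is impossible.

\subsection{Passage to infinite dimensions}
We return to \eqref{fw}. Constants now depend only on $\Delta,\nu,|G|,|B_0|$, and $L,c_0$ are those of the previous subsection for a suitable $\kappa$.

\begin{lemma}\label{doeblin}
If $\delta\le1$ and $|x-x'|^2\le e^{-L}\delta$, then $\dtv(X^{s,x}_{s+\delta},X^{s,x'}_{s+\delta})\le1-c_0$. Moreover, part (ii) of Theorem \ref{KS} holds.
\end{lemma}
\begin{proof}
We may take $s=0$. In (ii) it suffices to consider smooth cylindrical $\varrho$, bounded with all derivatives and vanishing for $t\le\tau$. Indeed, every bounded Borel $\varrho\ge0$ on $(\tau,\delta)\times H$ is a bounded a.e.\ limit of such functions for the two occupation measures, and monotone convergence does the rest. Both assertions are then stable under convergence in law at fixed times. We make three reductions.

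First, project the equation on the span of $e_1,\dots,e_n$. This preserves (A) and \eqref{ell}. The Galerkin solutions converge in mean square, by the Gronwall lemma with kernel $t^{-1/2}$. So we may assume $H=\R^n$.

Second, the diffusion matrix is $a+\Sigma_0$, where $a=a(\sigma(t,x))$ and $\Sigma_0=GG^*-I+\tilde G\tilde G^*\ge0$ is constant. The law of $X$ does not change if the noise is replaced by $a^{1/2}dW'+\Sigma_0^{1/2}dW''$, with $W',W''$ independent. Put
\[
\zeta_t=e^{tA}x+\int_0^te^{(t-r)A}\Sigma_0^{1/2}\,dW''_r .
\]
Conditionally on $W''$, the processes $X^{0,x}-\zeta$ and $X^{0,x'}-\zeta$ start from $0$ and $x'-x$. They solve the same equation, with coefficients $a(t,\cdot+\zeta_t)$ and $\beta=Bb(t,\cdot+\zeta_t)$. These satisfy \eqref{fin} with $\kappa=\Delta(2|G|+\Delta+|B_0|)$. Likewise $O^{0,x}_t-\zeta_t$ has conditional law $N(0,Q_t)$. It suffices to prove the conditional estimates and integrate them.

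Third, mollify $a$ and $\beta$ in $(t,x)$. The conditions \eqref{fin} are convex, so they persist. The solutions converge, because the coefficients are uniformly Lipschitz in $x$.

We are now in the smooth setting. For $\varphi\in C_b^\infty$ with $0\le\varphi\le1$, apply \eqref{osc} to $w(t,x)=\E\varphi(X^{t,x}_\delta)$. This gives the first assertion. For (ii), apply Lemma \ref{ABP}, with the given $\tau,\delta$ and $x_0=0$, to
\[
w(t,x)=-\frac12\,\E\int_t^\delta\varrho(r,X^{t,x}_r)\,\frac{dr}r,
\]
which satisfies $2t\,\mathcal Lw=\varrho$, and use $\Psi\le e^{C_1}$.
\end{proof}

The next lemma takes the place of the usual iteration over nested cylinders.

\begin{lemma}\label{iter}
Let $\zeta,\zeta'$ be $H$-valued random variables with $\dtv(\zeta,\zeta')\le1-c$ and $\E|\zeta-\zeta'|\le C_3r$, where $c,r>0$ and $C_3\ge1$. If $0<\alpha\le c/(2C_3)$, then every bounded $\alpha$-H\"older map $\varphi$ from $H$ to a Hilbert space satisfies
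\[
|\E\varphi(\zeta)-\E\varphi(\zeta')|\le(1-c/2)\,[\varphi]_\alpha\,r^\alpha .
\]
\end{lemma}
\begin{proof}
By duality and scaling we may assume that $\varphi$ is real valued, $[\varphi]_\alpha\le1$ and $r=1$. Then $|\varphi(x)-\varphi(y)|\le1+\alpha|x-y|$. The function $\varphi_1(x)=\inf_y\{\varphi(y)+\alpha|x-y|\}$ is $\alpha$-Lipschitz, and $0\le\varphi-\varphi_1\le1$. The left side is therefore at most $\alpha C_3+1-c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{KS} (i)]
Fix $t$ and a Lipschitz function $\varphi$ with $0\le\varphi\le1$. Put $w(s,x)=\E\varphi(X^{s,x}_t)$ and
\[
\mathcal N=\sup_{0<t-s\le1}(t-s)^{\alpha/2}[w(s,\cdot)]_\alpha .
\]
This is finite, since $w$ is bounded and uniformly Lipschitz in $x$. Let $r=|x-x'|$ and $\delta=e^Lr^2$.

If $\delta\le(t-s)/2$, then $\E|X^{s,x}_{s+\delta}-X^{s,x'}_{s+\delta}|\le r+C\sqrt\delta\le C_3r$, because the additive noises cancel and \eqref{ell} bounds the other terms. For small $\alpha$, the Markov property and Lemmas \ref{doeblin} and \ref{iter} give
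\[
|w(s,x)-w(s,x')|\le(1-c_0/2)\,2^{\alpha/2}\,\mathcal N\,(t-s)^{-\alpha/2}r^\alpha .
\]
If $\delta>(t-s)/2$, the left side is at most $1\le(2e^L)^{\alpha/2}(t-s)^{-\alpha/2}r^\alpha$. Choose $\alpha$ so small that also $(1-c_0/2)2^{\alpha/2}<1$. Then $\mathcal N\le(2e^L)^{\alpha/2}$, which is \eqref{tv}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secFB}
In this section constants depend only on $T$ and on the data in (A) and (B).

\subsection{Local solutions and the decoupling field}
For square integrable $\zeta$ and $g$, the linear equation $-dY=(A_1Y+g)\,ds-Z\,d\hat W$ on $[t,t_1]$, with $Y_{t_1}=\zeta$, has a unique mild solution \cite{HP91}. Since $A_1$ is dissipative, It\^o's formula applied to the resolvent approximations of $Y$ gives
\begin{equation}\label{ito}
|Y_s|^2+\E^{\F_s}\!\int_s^{t_1}\|Z_r\|_2^2\,dr\le\E^{\F_s}\Big[|\zeta|^2+2\int_s^{t_1}\langle Y_r,g_r\rangle\,dr\Big].
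\end{equation}
The mild formula gives $\|Y_s\|\le\|\zeta\|+\int_t^{t_1}\|g_r\|\,dr$. Combining the two,
\begin{equation}\label{lin}
\sup_s\|Y_s\|+\Big(\E\int_t^{t_1}\|Z_r\|_2^2\,dr\Big)^{1/2}\le3\Big(\|\zeta\|+\int_t^{t_1}\|g_r\|\,dr\Big).
\end{equation}

\begin{lemma}\label{bounds}
Every solution of \eqref{fb} on an interval $[t,T]$ satisfies
\begin{equation}\label{bmo}
|Y_s|^2+\E^{\F_s}\!\int_s^T\|Z_r\|_2^2\,dr\le C .
\end{equation}
If $X_t=x$ and $0\le s-t\le\delta\le1$, then
\begin{equation}\label{short}
\|X_s-O^{t,x}_s\|+\int_t^s\|f(r,X_r,Y_r,Z_r)\|\,dr\le C\sqrt\delta .
\end{equation}
\end{lemma}
\begin{proof}
By (B.2), $|f|\le C(1+|y|+\|z\|_2)$. So \eqref{ito} and Young's inequality bound the left side of \eqref{bmo} by $C+C\int_s^T\E^{\F_s}|Y_r|^2\,dr$. Conditioning on an earlier time and applying Gronwall's lemma gives \eqref{bmo}. Along the solution $b$ and $\sigma$ are then bounded, and $F$ and $f$ are bounded in $L^2(ds\otimes\mathbb P)$. This gives \eqref{short}.
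\end{proof}

Call $t_0\in[0,T]$ \emph{regular} if there is a Borel map $\theta:[t_0,T]\times H\to K$, Lipschitz in $x$ uniformly in time, with the following property. For every $t\ge t_0$ and every initial condition in $L^2(\Omega,\F_t;H)$, the system on $[t,T]$ has a unique solution, and $Y_s=\theta(s,X_s)$ a.s.\ for each $s$. The time $T$ is regular, with $\theta(T,\cdot)=\phi$. By \eqref{bmo}, $|\theta|\le C$ always.

\begin{lemma}\label{local}
There is $\epsilon_0\in(0,1]$ with the following property. If $t_1$ is regular and $\Lambda\ge1\vee[\theta(t_1,\cdot)]_1$, then $t_0=(t_1-\epsilon_0^2\Lambda^{-2})\vee0$ is regular. For $t\in[t_0,t_1]$, the solution on $[t,t_1]$ is $C\Lambda$-Lipschitz in its initial condition, in the norm \eqref{norm}.
\end{lemma}
\begin{proof}
Let $t\in[t_0,t_1]$ and $\tau=t_1-t$. Given a triple on $[t,t_1]$, insert it in $b,F,\sigma,f$. Let $X'$ be the solution of the resulting linear forward equation. Let $(Y',Z')$ be the solution of the resulting linear backward equation with terminal value $\theta(t_1,X'_{t_1})$.

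If two triples are at distance $D$ in the norm \eqref{norm}, the corresponding processes $X'$ are at distance at most $C\sqrt\tau D$. By \eqref{lin}, the new triples are at distance at most $C\Lambda\sqrt\tau D\le C\epsilon_0D$. For small $\epsilon_0$ the map is a contraction of ratio $1/2$. Its fixed point is $C\Lambda$-Lipschitz in the initial condition.

Concatenation with the solution on $[t_1,T]$ gives a solution on $[t,T]$. It is unique, because every solution satisfies $Y_{t_1}=\theta(t_1,X_{t_1})$. When $X_t=x$, the iterates depend only on the increments of $\hat W$ after $t$, so $\theta(t,x):=Y_t$ is deterministic. The identity $Y_t=\theta(t,X_t)$ extends to simple initial conditions, and then by continuity to all of them. By uniqueness it holds at later times too.

Finally, for $t<t'$ the mild formula and \eqref{short} show that
\[
|\theta(t,x)-e^{(t'-t)A_1}\theta(t',x)|\le[\theta(t',\cdot)]_1\|X_{t'}-x\|+C\sqrt{t'-t}\longrightarrow0\qquad(t\uparrow t').
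\]
Thus $\theta$ is left continuous in time, and hence Borel.
\end{proof}

Applying the lemma with $t_1=T$, we find $\delta_1\in(0,1\wedge T]$ such that $T-\delta_1$ is regular and
\begin{equation}\label{end}
[\theta(t,\cdot)]_1\le C\qquad\text{for }t\ge T-\delta_1 .
\end{equation}
It remains to bound the Lipschitz constant of $\theta$ on $[t_0,T]$ independently of the regular time $t_0$.

\subsection{H\"older estimate for the decoupling field}
\begin{proposition}\label{holder}
There are $\alpha\in(0,1)$ and $C$ such that $[\theta(t,\cdot)]_\alpha\le C$ on $[t_0,T]$ for every regular $t_0$.
\end{proposition}
\begin{proof}
The coefficients $b(s,x,\theta(s,x))$ and $\sigma(s,x,\theta(s,x))$ are Lipschitz in $x$. Since $|\theta|\le C$, they satisfy \eqref{ell} with constants independent of $t_0$. Let $L,c_0$ be the corresponding constants of Lemma \ref{doeblin}. Take $t_0\le t\le T-\delta_1$, put $r=|x-x'|$, and suppose that $\delta:=e^Lr^2\le\delta_1$. Let $X,X'$ be the forward components of the solutions starting from $x,x'$ at time $t$.

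We first remove $F$ by a change of measure. Put $\Sigma_s=G+\sigma(s,X_s,Y_s)$, so that $\Sigma_s\Sigma_s^*\ge\nu I$, and let
\[
\rho_s=\Sigma_s^*(\Sigma_s\Sigma_s^*)^{-1}F(s,X_s,Y_s,Z_s).
\]
By \eqref{bmo}, the martingale $-\int\langle\rho,dW\rangle$ has BMO norm at most $C$. The stochastic exponential $\mathcal E$ of a continuous BMO martingale is a martingale, and $\E\mathcal E_T^q\le C'$ for some $q>1$ and $C'$ depending only on a bound for that norm \cite[Theorems 2.3 and 3.1]{Kaz}. Under $\tilde{\mathbb P}=\mathcal E_T\mathbb P$, the process $X$ solves \eqref{fw} with the coefficients above. Define $\tilde{\mathbb P}'$ in the same way from $X'$.

For Borel $0\le\varphi\le1$, Lemma \ref{doeblin} and uniqueness in law give
\[
\tilde\E\,\varphi(X_{t+\delta})+\tilde\E'(1-\varphi)(X'_{t+\delta})\ge c_0 .
\]
One of the two terms is at least $c_0/2$. By H\"older's inequality, the same expectation under $\mathbb P$ is at least a constant $c>0$. Hence $\dtv(X_{t+\delta},X'_{t+\delta})\le1-c$ under $\mathbb P$. By \eqref{short} we also have $\E|X_{t+\delta}-X'_{t+\delta}|\le C_3r$.

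Choose $\alpha$ as in Lemma \ref{iter}, and let $\mathcal N=\sup_{s\ge t_0}[\theta(s,\cdot)]_\alpha<\infty$. The backward equation and \eqref{short} give
\[
\big|\theta(t,x)-e^{\delta A_1}\E\,\theta(t+\delta,X_{t+\delta})\big|\le C\sqrt\delta,
\]
and likewise for $x'$. Since $e^{\delta A_1}$ is a contraction and $r\le1$, Lemma \ref{iter} yields
\[
|\theta(t,x)-\theta(t,x')|\le\big((1-c/2)\mathcal N+C\big)r^\alpha .
\]
If $e^Lr^2>\delta_1$ or $t>T-\delta_1$, the same bound follows from $|\theta|\le C$ and \eqref{end}. Thus $\mathcal N\le2C/c$.
\end{proof}

\subsection{Lipschitz estimate, existence and uniqueness}
\begin{proposition}\label{lip}
There is a constant $C$ such that $[\theta(t,\cdot)]_1\le C$ on $[t_0,T]$ for every regular $t_0$.
\end{proposition}
\begin{proof}
Let $\Lambda=1\vee\sup_{s\ge t_0}[\theta(s,\cdot)]_1$ and $\tau=\epsilon^2\Lambda^{-2}$, where $\epsilon\in(0,\sqrt{\delta_1}\,]$ will be fixed below. Take $t_0\le t\le T-\delta_1$ and $x\in H$. We work on $[t,t+\tau]$, with the solution $(X,Y,Z)$ starting from $x$.

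\emph{Step 1: the solution is nearly deterministic.} Put $\bar x_s=e^{(s-t)A}x$ and $\bar y_s=\theta(s,\bar x_s)$. We claim that
\begin{equation}\label{omega}
\sup_s\|X_s-\bar x_s\|+\sup_s\|Y_s-\bar y_s\|+\Big(\E\int_t^{t+\tau}\|Z_s\|_2^2\,ds\Big)^{1/2}\le\omega(\tau),
\end{equation}
where $\omega(0+)=0$ and the function $\omega$ does not depend on $t_0,t,x,\Lambda$. For $X$ this follows from \eqref{short} and (A). For $Y$ it then follows from Proposition \ref{holder}. For $Z$, apply \eqref{lin} and \eqref{short} to the pair $(Y_s-e^{(t+\tau-s)A_1}\bar y_{t+\tau},Z_s)$.

\emph{Step 2: a shift of the noise.} Let $k\in H$ with $|k|\le\tau$. Define the deterministic functions
\[
\bar\Sigma_s=G+\sigma(s,\bar x_s,\bar y_s),\qquad v_s=-\tau^{-1}\bar\Sigma_s^*(\bar\Sigma_s\bar\Sigma_s^*)^{-1}e^{(s-t)A}k .
\]
Then $|v_s|\le C|k|/\tau$ and
\begin{equation}\label{steer}
e^{(s-t)A}k+\int_t^se^{(s-r)A}\bar\Sigma_rv_r\,dr=\Big(1-\frac{s-t}\tau\Big)e^{(s-t)A}k=:k_s .
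\end{equation}
The solution starting from $x+k$ is a functional of $(W,\tilde W)$. Let $(\hat X,\hat Y,\hat Z)$ be this functional evaluated at $(W+\int_t^\cdot v_r\,dr,\tilde W)$.

By the Cameron--Martin theorem this triple is well defined. It solves the same system, with the additional drift $(G+\sigma(s,\hat X_s,\hat Y_s))v_s$ in the forward equation and the additional driver $-\hat Z_s(v_s,0)$ in the backward one. Moreover
\[
\hat Y_t=\theta(t,x+k),\qquad \hat Y_{t+\tau}=\theta(t+\tau,\hat X_{t+\tau}).
\]
Its norm \eqref{norm} is finite: the Cameron--Martin density has all moments, and so does the unshifted solution, by \eqref{bmo} and the energy inequalities for BMO martingales.

\emph{Step 3: comparison.} Let $D$ be the distance between $(\hat X,\hat Y,\hat Z)$ and $(X,Y,Z)$ in the norm \eqref{norm}, and write $\omega=\omega(\tau)$. By \eqref{omega}, the additional drift differs from $\bar\Sigma_sv_s$ by at most $C(\omega+D)|k|/\tau$ in $L^2(\Omega)$. Using \eqref{steer} and $|k|\le\tau$, we get
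\[
\|\hat X_s-X_s-k_s\|\le C\sqrt\tau D+C\omega|k|.
\]
Since $k_{t+\tau}=0$, the terminal values of $\hat Y$ and $Y$ differ by at most $\Lambda$ times the right side. The additional driver satisfies
\[
\int_t^{t+\tau}\|\hat Z_s(v_s,0)\|\,ds\le C\tau^{-1/2}|k|(\omega+D)\le C\tau^{-1/2}\omega|k|+C\sqrt\tau D .
\]
Now apply \eqref{lin} to the difference of the backward equations, and recall that $\Lambda\sqrt\tau=\epsilon$. We obtain
\[
D\le|k|+C\epsilon D+C\epsilon^{-1}\omega\Lambda|k|,
\]
with $C$ independent of $\epsilon$. Fix $\epsilon$ so that $C\epsilon\le1/2$. Then
\[
|\theta(t,x+k)-\theta(t,x)|\le D\le(2+C\omega\Lambda)|k|.
\]
Subdividing segments removes the restriction $|k|\le\tau$. Together with \eqref{end}, this gives
\[
\Lambda\le C+C\,\omega(\epsilon^2\Lambda^{-2})\,\Lambda .
\]
Since $\omega(0+)=0$, the number $\Lambda$ is bounded independently of $t_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
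By Proposition \ref{lip}, Lemma \ref{local} can be applied repeatedly, starting from $T$, with steps of a fixed positive length. After finitely many steps we find that $0$ is regular. This gives existence, uniqueness and the function $\theta$. The Lipschitz dependence on $x$ follows by composing the estimates of Lemma \ref{local} over these steps.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ABOS} D. Addona, D. Bignamini, C. Orrieri, L. Scarpa, Pathwise uniqueness by noise for singular stochastic PDEs, arXiv:2512.17736.
\bibitem{Anto} F. Antonelli, Backward-forward stochastic differential equations, Ann. Appl. Probab. 3 (1993).
\bibitem{ABGP} S. Athreya, R. Bass, M. Gordina, E. Perkins, Infinite dimensional stochastic differential equations of Ornstein--Uhlenbeck type, Stochastic Process. Appl. 116 (2006).
\bibitem{Cab} X. Cabr\'e, Nondivergent elliptic equations on manifolds with nonnegative curvature, Comm. Pure Appl. Math. 50 (1997).
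\bibitem{Cor} H. O. Cordes, \"Uber die erste Randwertaufgabe bei quasilinearen Differentialgleichungen zweiter Ordnung in mehr als zwei Variablen, Math. Ann. 131 (1956).
\bibitem{dFSW} F. de Feo, A. \'Swi\c{e}ch, L. Wessels, Stochastic optimal control in Hilbert spaces: $C^{1,1}$ regularity of the value function and optimal synthesis via viscosity solutions, arXiv:2310.03181.
\bibitem{D02} F. Delarue, On the existence and uniqueness of solutions to FBSDEs in a non-degenerate case, Stochastic Process. Appl. 99 (2002).
\bibitem{D03} F. Delarue, Estimates of the solutions of a system of quasi-linear PDEs. A probabilistic scheme, S\'eminaire de Probabilit\'es XXXVII, Lecture Notes in Math. 1832, Springer, 2003.
\bibitem{FU} D. Feyel, A. S. \"Ust\"unel, Monge--Kantorovitch measure transportation and Monge--Amp\`ere equation on Wiener space, Probab. Theory Related Fields 128 (2004).
\bibitem{Gua} G. Guatteri, On a class of forward-backward stochastic differential systems in infinite dimensions, J. Appl. Math. Stoch. Anal. (2007).
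\bibitem{GM} G. Guatteri, F. Masiero, On the existence of optimal controls for SPDEs with boundary-noise and boundary-control, arXiv:1110.6534.
\bibitem{Han} Y. Han, Weak uniqueness for the stochastic heat equation with nondegenerate diffusion: the full H\"older regime, arXiv:2611.07310.
\bibitem{HP91} Y. Hu, S. Peng, Adapted solution of a backward semilinear stochastic evolution equation, Stochastic Anal. Appl. 9 (1991).
\bibitem{HP95} Y. Hu, S. Peng, Solution of forward-backward stochastic differential equations, Probab. Theory Related Fields 103 (1995).
\bibitem{Kaz} N. Kazamaki, Continuous Exponential Martingales and BMO, Lecture Notes in Math. 1579, Springer, 1994.
\bibitem{K76} N. V. Krylov, Sequences of convex functions and estimates of the maximum of the solution of a parabolic equation, Siberian Math. J. 17 (1976).
\bibitem{K87} N. V. Krylov, Nonlinear Elliptic and Parabolic Equations of the Second Order, Reidel, 1987.
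\bibitem{KS} N. V. Krylov, M. V. Safonov, A certain property of solutions of parabolic equations with measurable coefficients, Math. USSR Izv. 16 (1981).
\bibitem{MPY} J. Ma, P. Protter, J. Yong, Solving forward-backward stochastic differential equations explicitly: a four step scheme, Probab. Theory Related Fields 98 (1994).
\bibitem{Moo} C. Mooney, A proof of the Krylov--Safonov theorem without localization, Comm. Partial Differential Equations 44 (2019).
\bibitem{PZ} S. Peszat, J. Zabczyk, Strong Feller property and irreducibility for diffusions on Hilbert spaces, Ann. Probab. 23 (1995).
\bibitem{Pri} E. Priola, An optimal regularity result for Kolmogorov equations and weak uniqueness for some critical SPDEs, Ann. Probab. 49 (2021); correction, arXiv:2210.07096.
\bibitem{PW} E. Priola, F.-Y. Wang, Gradient estimates for diffusion semigroups with singular coefficients, J. Funct. Anal. 236 (2006).
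\bibitem{Ram} R. Ramer, On nonlinear transformations of Gaussian measures, J. Funct. Anal. 15 (1974).
\bibitem{Sav} O. Savin, Small perturbation solutions for elliptic equations, Comm. Partial Differential Equations 32 (2007).
\bibitem{Tso} K. Tso, On an Aleksandrov--Bakel'man type maximum principle for second-order parabolic equations, Comm. Partial Differential Equations 10 (1985).
\end{thebibliography}
\end{document}
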